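\documentclass[oneside,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\ccat}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\mfrak}{\mathfrak{m}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Local Smith--Toda complexes at small primes}
\author{Claude}
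\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Smith--Toda complex $V(n-1)$ fails to exist even $K(n)$-locally as soon as $n \geq p$.
\end{abstract}

\maketitle

\section{Introduction}

The Brown--Peterson homology of a spectrum is a comodule over $BP_{*}BP$, and one would like to know which comodules occur in this way. The basic examples are the quotients of $BP_{*}$ by the invariant prime ideals $I_{n} = (p, v_{1}, \ldots, v_{n-1})$. A finite $p$-local spectrum with homology $BP_{*}/I_{n}$ is called a Smith--Toda complex and is written $V(n-1)$.

Whether it exists depends on the size of the prime. Adams, Smith and Toda constructed $V(k)$ for $k \leq 3$ and $p > 2k$ \cite{Ada66}, \cite{Smi70}, \cite{Tod71}. Recent preprints construct each $V(k)$ at some prime \cite{Ope26}, and $V(4)$ at all $p \geq 11$ \cite{Ang26}. In the other direction, Nave proved that $V(\frac{p+1}{2})$ does not exist for $p \geq 7$ \cite{Nav10}.

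For the purposes of chromatic homotopy theory at height $n$, it is enough to have a spectrum $X$, not necessarily finite, with
\[
E(n)_{*}X \simeq E(n)_{*}/I_{n} = K(n)_{*}.
\]
We call this a \emph{local Smith--Toda complex} of height $n$. Its existence is equivalent to that of a $K(n)$-local spectrum whose Morava module is the residue field $E_{*}/\mfrak$ of Morava $E$-theory. Informally, one is asking for a continuous action of the Morava stabilizer group on Morava $K$-theory, compatible with the action on $E$.

The local problem is much easier to solve than the global one. Shimomura and Yosimura constructed $X$ at odd primes with $2p > n^{2}+n$ \cite{SY86}. When $2p-2 > n^{2}+n$, sparsity and finite cohomological dimension even allow one to realize all $E_{*}E$-comodules \cite{Pst21} and all finitely generated Morava modules \cite[Theorem C]{BHN22}.

For the same reason, nonexistence is harder to prove. The skeleta of $V(n-1)$ include all the smaller Smith--Toda complexes, so that globally one obstruction disposes of all greater heights. A local complex has no such skeleta. Moreover, it is $E(n-1)$-acyclic, and so for $n \geq p$ it is invisible to the theories of height $p-1$ used by Nave. The Euler characteristic obstructions of Levy \cite{Lev22} and of Carrick and Hill \cite{CH25} are defined only for finite spectra. To our knowledge, there was no odd prime at which a local Smith--Toda complex was known not to exist at some height.

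We show that at every prime they exist at only finitely many heights, with a linear bound.

\begin{theorem}[\ref{thm:main}, \ref{cor:residue_field}]
\label{thm:intro}
If $n \geq p$, there is no spectrum $X$ with $E(n)_{*}X \simeq K(n)_{*}$. More generally, if $J \subseteq E(n)_{*}$ is a proper invariant ideal containing $I_{p}$, then the comodule $E(n)_{*}/J$ is not the homology of a spectrum.
\end{theorem}

At $p = 2$ and $p = 3$ this solves the local problem completely: the complex exists if and only if $n < p$. At larger primes we do not determine whether the bound is sharp.

The proof computes part of the first obstruction to realization. The ring spectra involved have homotopy only in degrees divisible by $2p-2$, which makes this obstruction easy to isolate, and we find that it has a component
\[
\theta = h \cdot e^{p-1} \in H^{p}(S(n))
\]
in the cohomology of the Morava stabilizer algebra. Here $h$ is the class detecting $\alpha_{1}$, and $e$ classifies $I_{p}/I_{n}I_{p}$ as an extension by the line spanned by $p$. We then show that $\theta \neq 0$ for all $n \geq p$.

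The link between $\alpha_{1}$ and $p$-th extended powers goes back to Toda \cite{Tod68}, and enters here through a theorem of Steinberger \cite{BMMS86}. To compute the obstruction, we compare a commutative algebra with exterior homotopy to a free algebra in weight $p$. This method is due, in a cohomological setting, to Petrov, who used it to show that the de Rham complex need not decompose \cite[Theorem 4.1]{Pet23}; we prove the version we need directly. The nonvanishing of $\theta$ is established using Ravenel's filtration of $S(n)$ \cite[\S 6.3]{Rav04} and the customary counting of base $p$ digits in the May spectral sequence.

\section{Local Smith--Toda complexes at small primes}

From now on $n \geq p$, so that in particular $n \geq 2$, and we put $q = 2p-2$. We use the Araki generators $v_{i}$, with $v_{0} = p$. The symbol $\doteq$ means equality up to a factor in $\F_{p}^{\times}$.

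The quotient $\Sigma(n) = E(n)_{*}E(n)/I_{n}$ is a Hopf algebra over $K(n)_{*}$. Setting $v_{n} = 1$ gives the Morava stabilizer algebra
\[
S(n) = \F_{p}[t_{1}, t_{2}, \ldots]/(t_{i}^{p^{n}} - t_{i}),
\]
graded by $\Z/(2p^{n}-2)$, and identifies graded comodules over the two \cite[\S 6.2]{Rav04}. Everything below lies in even degrees, and we call half of the degree the \emph{content}. Thus, content takes values in $\Z/(p^{n}-1)$, and $t_{i}^{p^{j}}$ has content $p^{i+j} - p^{j}$.

Consider the $S(n)$-comodule $W$ corresponding to $I_{p}/I_{n}I_{p}$, where both ideals are taken in $E(n)_{*}$. It has a basis $w_{0}, \ldots, w_{p-1}$ given by the classes of $v_{0}, \ldots, v_{p-1}$. By the formula for the right unit modulo the square of $(p, v_{1}, \ldots)$ \cite[4.3.2]{Rav04}, the coaction is
\begin{equation}
\label{eq:coaction}
w_{i} \mapsto \sum_{0 \leq j \leq i} w_{j} \otimes t_{i-j}^{p^{j}}, \qquad t_{0} = 1.
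\end{equation}
In particular, $w_{0}$ is primitive. Let $Q = W/w_{0}$, and let $e \in \Ext^{1}_{S(n)}(Q, \F_{p})$ classify the extension $\F_{p} \to W \to Q$.

Since $e$ is of odd degree, the symmetric group acts on $e^{\otimes (p-1)} \in \Ext^{p-1}(Q^{\otimes (p-1)}, \F_{p})$ by the sign. This class therefore comes from a unique class $e^{p-1}$ on the direct summand $\Lambda^{p-1}Q$, which is a line with trivial coaction. Writing $h = [t_{1}] \in H^{1}(S(n))$, we define
\[
\theta := h \cdot e^{p-1} \in H^{p}(S(n)).
\]
Its content is
\[
\lambda = (p-1) + \sum_{i=1}^{p-1}(p^{i}-1) = p + p^{2} + \ldots + p^{p-1}.
\]

Our first task is to show that $\theta$ is nonzero. For this we need the following description of the stabilizer algebra, in which $m = \frac{pn}{p-1}$.

\begin{theorem}[{\cite[6.3.1--6.3.3]{Rav04}}]
\label{thm:ravenel}
Let $d_{i} = i$ for $i \leq m$ and $d_{i} = p d_{i-n}$ for $i > m$. There is an increasing filtration of the Hopf algebra $S(n)$ in which $t_{i}^{p^{j}}$ has filtration $d_{i}$. The associated graded $\gr S(n)$ is dual to the restricted enveloping algebra $u(\lie)$ of a restricted Lie algebra with basis $x_{i,j}$ dual to $t_{i}^{p^{j}}$, where $i \geq 1$ and $j \in \Z/n$. The bracket is
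\[
[x_{i,j}, x_{k,l}] = \delta_{i+j, l} \, x_{i+k, j} - \delta_{k+l, j} \, x_{i+k, l}
\]
if $i+k \leq m$ and zero otherwise, with Kronecker symbols taken modulo $n$. The restriction $x_{i,j}^{[p]}$ vanishes if $i+n < m$, is a linear combination of the $x_{m,l}$ if $i+n = m$, and is $\pm x_{i+n, j+1}$ if $i+n > m$.
\end{theorem}

\begin{lemma}
\label{lem:no_sources}
The content $\lambda$ part of $H^{p-1}(\gr S(n))$ is concentrated in filtration $\binom{p}{2}$.
\end{lemma}

\begin{proof}
We filter once more. Give $x_{i,j}$ the \emph{order} $c_{i}$, where $c_{i} = 2i-1$ for $i \leq m$ and $c_{i} = pc_{i-n}+1$ for $i > m$. A nonzero bracket of two basis elements has order one more than the sum of their orders. A nonzero $x_{i,j}^{[p]}$ has order $pc_{i}+1$ if $i+n > m$, and order $pc_{i}+p-1$ if $i+n = m$. Hence the associated graded of $u(\lie)$ with respect to order is a truncated polynomial algebra, and we obtain a May spectral sequence \cite{May66}
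\[
E_{1} = \Lambda(h_{i,j}) \otimes \F_{p}[b_{i,j}] \Rightarrow H^{*}(\gr S(n)).
\]
At $p = 2$, the first page is instead $\F_{2}[h_{i,j}]$ and we set $b_{i,j} = h_{i,j}^{2}$. The spectral sequence preserves both content and the filtration degree of Theorem \ref{thm:ravenel}, and it is finite-dimensional in each filtration degree. Its first differential is a derivation, dual to those brackets and restrictions which raise the order by exactly one:
\begin{equation}
\label{eq:may_differential}
d h_{i,j} =
\begin{cases}
\pm \sum_{0 < l < i} h_{l,j} h_{i-l, j+l} & \text{if } i \leq m, \\
\pm b_{i-n, j-1} & \text{if } i > m.
\end{cases}
\end{equation}
When $p = 2$ and $i = m = 2n$, this holds only modulo the classes $b_{n,l}$, which will not matter.

We first determine the monomials of cohomological degree $p-1$ and content $\lambda$. Each generator has content of the form $p^{y} - p^{x}$ with $x, y \in \Z/n$, where $x = j$ in the case of $h_{i,j}$. Our monomial is a product of $r$ generators with $1 \leq r \leq p-1$, so that
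\[
p^{y_{1}} + \ldots + p^{y_{r}} \equiv (p + \ldots + p^{p-1}) + p^{x_{1}} + \ldots + p^{x_{r}} \pmod{p^{n}-1}.
\]
Call a nonempty sum of powers $p^{j}$, $j \in \Z/n$, reduced if no power occurs $p$ times. A reduced sum is the base $p$ expansion of an integer between $1$ and $p^{n}-1$, so it is determined by its residue. The left side above is reduced, and the right side has more terms, so the right side is not reduced. As $n \geq p$, the powers $p, \ldots, p^{p-1}$ are distinct. This forces $r = p-1$ and $x_{1} = \ldots = x_{r} = a$ for some $1 \leq a \leq p-1$. In particular, all of the generators have degree one, and the monomial is of the form
\[
h_{T,a} = \prod_{i \in T} h_{i,a},
\]
where $T$ is a set of $p-1$ positive integers and $1 \leq a \leq p-1$.

If $T = \{1, \ldots, p-1\}$, then $h_{T,a}$ has filtration $\binom{p}{2}$. It is thus enough to show that no other $h_{T,a}$ can appear in a cycle. We do so by finding a monomial which occurs in $d h_{T,a}$ and in no other $d h_{T',a'}$. Let $i$ be the largest element of $T$, so that $i \geq p$. If $i > m$, then by (\ref{eq:may_differential}) the monomial $b_{i-n,a-1} h_{T \setminus \{i\}, a}$ has this property.

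Suppose that $i \leq m$. The integers $1, \ldots, p-1$ are distinct and nonzero modulo $n$, so one of them, say $l$, is congruent to none of the $p-2$ elements of $T \setminus \{i\}$. We have $l < i$, and we take
\[
\mu = h_{i-l, a+l} \cdot h_{(T \setminus \{i\}) \cup \{l\}, a}.
\]
Assume that $\mu$ is, up to sign, the term of $d h_{T',a'}$ obtained by replacing $h_{i',a'}$ with $h_{l',a'}h_{i'-l',a'+l'}$. Then $a' = a$. Indeed, for $p = 2$ both are equal to $1$, while for odd $p$ at least two factors of $\mu$ have second index $a'$, and only one has second index different from $a$. Comparing that exceptional factor gives $l' \equiv l$ modulo $n$ and $i'-l' = i-l$. Comparing the other factors gives $(T' \setminus \{i'\}) \cup \{l'\} = (T \setminus \{i\}) \cup \{l\}$. By the choice of $l$ we have $l' = l$, and so $i' = i$ and $T' = T$. Hence $\mu$ arises exactly once, as required.
\end{proof}

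\begin{prop}
\label{prop:theta_nonzero}
The class $\theta \in H^{p}(S(n))$ is nonzero.
\end{prop}

\begin{proof}
By (\ref{eq:coaction}), placing $w_{i}$ in filtration $i$ makes $W$ into a filtered comodule, and $e$ is represented by the filtration-preserving cocycle $w_{i} \mapsto t_{i}$. The line $\Lambda^{p-1}Q$ lies in filtration $\binom{p}{2}$. It follows that $\theta$ is represented by a cobar cocycle $z$ of filtration at most $f = \binom{p}{2}+1$, whose image in filtration degree $f$ represents the class $\overline{\theta} \in H^{p}(\gr S(n))$ constructed in the same way from $\gr W$.

We claim that $\overline{\theta} \neq 0$. Let $x = x_{1,0} + \ldots + x_{1,p-2}$. Since $n \geq p$, the Lie algebra generated by the summands is spanned by the $x_{i,j}$ with $0 \leq j < i+j \leq p-1$, so all of their $p$-fold brackets vanish. Their restrictions vanish as well, because $1+n < m$. By Jacobson's formula $x^{[p]} = 0$, and we can restrict to the Hopf subalgebra $\F_{p}[x]/x^{p}$ of $u(\lie)$.

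By (\ref{eq:coaction}), $x$ takes $w_{i}$ to $w_{i-1}$ for $1 \leq i \leq p-1$, so $\gr W$ restricts to a free module. Consequently $e$ becomes an isomorphism in the stable module category, and so does $e^{\otimes(p-1)}$. This shows that the restriction of $e^{p-1}$ is nonzero. The class $h$ restricts to a generator of the first cohomology group of $\F_{p}[x]/x^{p}$. The cohomology ring is $\Lambda(h) \otimes \F_{p}[b]$ with $|b| = 2$ if $p$ is odd, and $\F_{2}[h]$ if $p = 2$, so multiplication by $h$ is injective in degree $p-1$. This proves the claim.

Now suppose that $z = dy$, and choose $y$ of content $\lambda$ and of the least possible filtration $f'$. As $\overline{\theta} \neq 0$, we have $f' > f$. The leading term of $y$ is then a cocycle for $\gr S(n)$, and by Lemma \ref{lem:no_sources} it is a coboundary. Changing $y$ by a coboundary, we can lower its filtration, which is a contradiction.
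\end{proof}

We now turn to topology. Let $E$ be the Morava $E$-theory of the Honda formal group law over $\F_{p^{n}}$. It is an $\mathbb{E}_{\infty}$-ring with an action of the stabilizer group \cite{GH04}, and we let $\Ebar$ be its homotopy fixed points under the central subgroup $\mu_{p-1} \subseteq \Z_{p}^{\times}$. This is a Landweber exact $\mathbb{E}_{\infty}$-ring whose coefficients are the $E(n)_{*}$-subalgebra of $E_{*}$ formed by the elements of degree divisible by $q$.

We work in cosimplicial spectra, with the levelwise smash product and $t$-structure. Tensor products are derived, commutative means $\mathbb{E}_{\infty}$, and discrete rings are identified with their Eilenberg--MacLane spectra. Consider the commutative algebras
\[
R = \tau_{\geq 0}(\Ebar^{\wedge \bullet+1}), \qquad A = \pi_{0}R, \qquad P = A/I_{p}, \qquad k = A/I_{n},
\]
where we divide by the degree zero part of each ideal, and the $k$-module $N = \pi_{q}R/I_{n}$. By Landweber exactness, $R^{s}$ is flat over $R^{0}$ along each of the $s+1$ vertex maps, and $\pi_{*}R^{s}$ is polynomial over $A^{s}$ on a class $y$ of degree $q$.

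Let $\ccat$ be the full subcategory of those $k$-modules $M$ for which every vertex map induces an equivalence $k^{s} \otimes_{k^{0}} M^{0} \simeq M^{s}$. As $k^{0} = \F_{p^{n}}$ is a field, $\ccat$ is closed under colimits, tensor products and truncations, and all of these can be computed on $M^{0}$. The Hopf algebroid $\Ebar_{*}\Ebar/I_{n}$ is obtained from $\Sigma(n)$ by the faithfully flat base change $K(n)_{*} \to \Ebar_{*}/I_{n}$, which affects neither comodules nor their cohomology \cite{Hov02}. Thus, the heart of $\ccat$ is the category of graded $S(n)$-comodules concentrated in degrees divisible by $q$. Maps out of $k$ are computed by totalization, that is, by the cobar complex, so that
\[
[M, \Sigma^{s}M'] \simeq \Ext^{s}_{S(n)}(M, M')
\]
for $M, M'$ in the heart with $M$ finite-dimensional, compatibly with products. In these terms, $N$ is the trivial comodule of content $1-p$, and our two classes are maps $h \colon k \to \Sigma N$ and $e \colon Q \to \Sigma k$.

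Levelwise, $\tau_{\geq 1}R$ is a free $R$-module on $y$, and so
\begin{equation}
\label{eq:bottom_class}
\tau_{\geq 1}(A \otimes_{R} k) \simeq \Sigma (\tau_{\geq 1}R) \otimes_{R} k \simeq \Sigma^{2p-1}N.
\end{equation}
This gives a cofibre sequence $A \otimes_{R} k \to k \to \Sigma^{2p}N$ of $(A,k)$-bimodules. Tensoring with an $A$-module $M$, we get a natural cofibre sequence of $k$-modules
\begin{equation}
\label{eq:obstruction_sequence}
M \otimes_{R} k \longrightarrow M \otimes_{A} k \xrightarrow{\ \partial_{M}\ } \Sigma^{2p} M \otimes_{A} N.
\end{equation}

For $M = P$, the first arrow is a map of commutative algebras in $\ccat$, which we write as $\widetilde{B} \to B$. Since $I_{p}$ is generated by a regular sequence, $\pi_{*}B$ is the exterior algebra on $\pi_{1}B = W$. We define
\[
\partial \colon B \to \Sigma^{2p} P \otimes_{A} N \to \Sigma^{2p} N
\]
as $\partial_{P}$ followed by truncation. Both of these maps are $\widetilde{B}$-linear. The following shows that $\partial$ obstructs realization.

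\begin{prop}
\label{prop:obstruction}
Let $J \subseteq E(n)_{*}$ be a proper invariant ideal containing $I_{p}$. If there is a spectrum $X$ with $E(n)_{*}X \simeq E(n)_{*}/J$ as comodules, then $\partial$ is null as a map in $\ccat$.
\end{prop}

\begin{proof}
Let $\widetilde{M} = \tau_{\geq 0}(\Ebar^{\wedge \bullet+1} \wedge X)$ and $M = \widetilde{M} \otimes_{R} A$. Before taking connective covers, the homotopy groups are concentrated in degrees divisible by $q$, and $y$ acts invertibly on them. As $M$ is levelwise the cofibre of $y$ on $\widetilde{M}$, it is discrete and isomorphic to $\pi_{0}\widetilde{M} \simeq A/J$.

We have $M \otimes_{A} k \simeq \widetilde{M} \otimes_{R} k$, so the $R$-linear map $\widetilde{M} \to M$ induces a section of the first arrow of (\ref{eq:obstruction_sequence}). Hence $\partial_{M}$ is null. Because $I_{p} \subseteq J \subseteq I_{n}$, there is a projection $P \to M$, and it induces an isomorphism $\pi_{0}(P \otimes_{A} N) \simeq \pi_{0}(M \otimes_{A} N)$. By naturality, $\partial$ factors through $\partial_{M}$.
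\end{proof}

We will compute the restriction of $\partial$ to the top homotopy object $\tau_{\geq p}B = \Sigma^{p}\Lambda^{p}W$, using the multiplication. Throughout, we identify $\Lambda^{p-1}Q$ with $\Lambda^{p}W$ by means of $w_{0} \wedge -$.

Write $\Sym^{w}(V) = (V^{\otimes w})_{h\Sigma_{w}}$, and $\Sym(V)$ for the free commutative algebra, graded by the \emph{weight} $w$. In $\F_{p}$-modules, let $U = \Sigma \F_{p}$, with generator $\tau_{0}$, and let $F = \Sym(U)$. We need two classical facts.
\begin{enumerate}
\item[(a)] We have $\Sym^{w}(U) = 0$ for $1 < w < p$. The object $\Sym^{p}(U)$ is $(2p-2)$-connective, and its homotopy in degree $2p-2$ is spanned by one class $\xi$, namely $\beta Q^{1}\tau_{0}$ for odd $p$ and $\tau_{0}^{2}$ for $p = 2$. For $w > p$, the object $\Sym^{w}(U)$ is $(2p-1)$-connective. This is read off from the homology of extended powers \cite[IX.2.1]{BMMS86}.
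\item[(b)] The algebra map $F \to \F_{p} \otimes_{\Sph} \F_{p}$ which takes $\tau_{0}$ to a generator in degree one takes $\xi$ to a generator in degree $2p-2$. This is clear for $p = 2$, and is Steinberger's theorem for odd $p$ \cite[III.2.3]{BMMS86}.
\end{enumerate}
Let $C = \F_{p} \otimes_{\Z} \F_{p}$, so that $\pi_{*}C = \Lambda(\tau_{0})$, and let $\Fbar$ be the fibre of $F \to \F_{p} \otimes_{\Sph} \F_{p} \to C$. Its homotopy is that of $\bigoplus_{w \geq p} \Sym^{w}(U)$.

We regard $\F_{p}$-modules as objects of $\ccat$ by extension of scalars along $\F_{p} \to k$, without changing their names. Their homotopy objects are sums of copies of $k$. The unit maps $\Sph \to R$ and $\Z \to A$ give a commutative square of algebras in $\ccat$
\begin{equation}
\label{eq:square}
\begin{tikzcd}
F \arrow[r] \arrow[d] & \widetilde{B} \arrow[d] \\
C \arrow[r] & B,
\end{tikzcd}
\end{equation}
and we normalize $\tau_{0}$ so that its image in $\pi_{1}B$ is $w_{0}$. The computation of $\partial$ takes place in the algebra $B \otimes_{F} k$, which is analysed in the next two lemmas.

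\begin{lemma}
\label{lem:extended_power}
Let $U \to V \to V/U \xrightarrow{\epsilon} \Sigma U$ be a cofibre sequence in $\ccat$, and let $\Phi(V)$ be the fibre of $\Sym^{p}(V) \to \Sym^{p}(V/U)$. There is a cofibre sequence
\[
\Sym^{p}(U) \to \Phi(V) \to U \otimes \Sym^{p-1}(V/U) \xrightarrow{\ \delta\ } \Sigma \Sym^{p}(U).
\]
The composite of $\delta$ with the truncation $\Sigma \Sym^{p}(U) \to \Sigma^{2p-1}k$ agrees up to a unit with
\[
U \otimes \Sym^{p-1}(\epsilon) \colon U \otimes \Sym^{p-1}(V/U) \to U \otimes \Sym^{p-1}(\Sigma U) \simeq \Sigma^{2p-1}k.
\]
\end{lemma}

\begin{proof}
The two-step filtration $U \to V$ induces a decreasing filtration of $\Sym^{p}(V)$ with graded pieces $\Sym^{j}(U) \otimes \Sym^{p-j}(V/U)$, and $\Phi(V)$ is the part with $j \geq 1$. By (a), only $j = 1$ and $j = p$ contribute to it. This gives the cofibre sequence, naturally in the object $V$ under $U$.

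The map $V \to 0$ under $U$ induces $\epsilon$ on cofibres. By naturality, $\delta$ is the composite of $U \otimes \Sym^{p-1}(\epsilon)$ with the boundary map $\delta_{0} \colon \Sigma^{2p-1}k \to \Sigma \Sym^{p}(U)$ belonging to $V = 0$. The cofibre of $\delta_{0}$ is $\Sigma \Phi(0) \simeq \Sym^{p}(\Sigma U)$, which is $2p$-connective. Hence $\delta_{0}$ is surjective, and so bijective, on $\pi_{2p-1}$.
\end{proof}

\begin{lemma}
\label{lem:quotient}
Let $Y = B \otimes_{F} k$ and $Z = C \otimes_{F} k$. Then
\begin{enumerate}
\item $\pi_{i}Y = 0$ for $p \leq i \leq 2p-2$, and $\pi_{2p-1}Z \simeq \pi_{2p-1}Y \simeq k$;
\item $\Hom(\pi_{2p}Y, N) = 0$;
\item the composite $g \colon \tau_{\geq p}B \to \tau_{\geq p}Y \to \Sigma^{2p-1}\pi_{2p-1}Y$ satisfies $g \doteq \Sigma^{p}e^{p-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cofibre sequence $k \to Z \to \Sigma \Fbar \otimes_{F} k$ and (a) show that the first homotopy object of $Z$ in positive degree is $\pi_{2p-1}Z \simeq k$, generated by the suspension of $\xi$. We have $Y \simeq B \otimes_{C} Z$. The module $\pi_{*}B$ is free over $\pi_{*}C$, and $\tau_{0}$ maps to zero in $Z$, so
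\begin{equation}
\label{eq:homotopy_of_Y}
\pi_{*}Y \simeq \Lambda^{*}Q \otimes \pi_{*}Z.
\end{equation}
As $Q$ has dimension $p-1$, this proves the first part. It also shows that $\pi_{2p}Y$ is the sum of $Q$ and of copies of $k$, so it is concentrated in contents $p^{i}-1$ with $0 \leq i \leq p-1$. None of these is the content $1-p$ of $N$, because $0 < p^{i}+p-2 < p^{n}-1$. This proves the second part.

For the third part, we pass to an associated graded. The Whitehead tower is lax symmetric monoidal, so $\tau_{\geq *}C \to \tau_{\geq *}B$ is a map of filtered commutative algebras. Placing $U$ in filtration one makes $F$ into a free filtered algebra mapping to $\tau_{\geq *}C$. Forming the relative tensor product in filtered objects, we obtain a filtration
\[
\ldots \to Y^{2} \to Y^{1} \to Y^{0} = Y, \qquad \gr Y \simeq \gr B \otimes_{F} k,
\]
where $F$ is graded by weight and $\gr^{w}B = \Sigma^{w}\Lambda^{w}W$. Each $Y^{w}$ is $w$-connective, since this property of filtered objects is preserved by colimits and tensor products.

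The argument for (\ref{eq:homotopy_of_Y}) applies equally to $\gr Y$. Now $Q$ has weight one, the homotopy of $\gr C \otimes_{F} k$ in positive degrees has weight at least $p$, and its class in degree $2p-1$ has weight exactly $p$. Thus $\gr^{w}Y$ is concentrated in degree $w$ for $w < p$, is $(2p-1)$-connective for $w = p$, and is $2p$-connective for $w > p$. It follows that $Y^{p+1}$ is $2p$-connective and that $Y^{p} \simeq \tau_{\geq p}Y$. Since $\tau_{\geq p}B = \gr^{p}B$, we conclude that $g$ is the map $\gr^{p}B \to \gr^{p}Y$ followed by truncation.

The inclusion of $\Sigma W = \gr^{1}B$ extends to a map $\Sym(\Sigma W) \to \gr B$ of graded $F$-algebras. It is an equivalence in weights $w < p$, where $w!$ is invertible. Its cofibre is therefore an $F$-module concentrated in weights at least $p$, and the weight $p$ part of such a module is unchanged by $- \otimes_{F} k$. As $\Sym(\Sigma W) \otimes_{F} k \simeq \Sym(\Sigma Q)$, we get a pushout square
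\[
\begin{tikzcd}
\Sym^{p}(\Sigma W) \arrow[r] \arrow[d] & \gr^{p}B \arrow[d] \\
\Sym^{p}(\Sigma Q) \arrow[r] & \gr^{p}Y.
\end{tikzcd}
\]
In the notation of Lemma \ref{lem:extended_power}, this says that $\gr^{p}Y$ is the cofibre of $\Phi(\Sigma W) \to \Sigma^{p}\Lambda^{p}W$.

The restriction of the latter map to $\Sym^{p}(U)$ vanishes on $\pi_{p}$, by connectivity if $p$ is odd and because $w_{0} \wedge w_{0} = 0$ if $p = 2$. Its source is $p$-connective and its target is concentrated in degree $p$, so it is null. Hence our map factors as
\[
\Phi(\Sigma W) \to U \otimes \Sym^{p-1}(\Sigma Q) \simeq \Sigma^{p}\Lambda^{p-1}Q \to \Sigma^{p}\Lambda^{p}W,
\]
where the last arrow is the isomorphism $w_{0} \wedge -$, as one sees on $\pi_{p}$. This identifies $\gr^{p}B \to \gr^{p}Y$ with the boundary map $\delta$ for $V = \Sigma W$. In this case $\epsilon = \pm \Sigma e$, and Lemma \ref{lem:extended_power} gives $g \doteq \Sigma^{p}e^{p-1}$.
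\end{proof}

\begin{prop}
\label{prop:obstruction_is_theta}
The restriction of $\partial$ to $\tau_{\geq p}B$ agrees with $\Sigma^{p}\theta$ up to a unit.
\end{prop}

\begin{proof}
Taking vertical fibres in (\ref{eq:square}) and truncating, we obtain a map of $F$-modules
\[
\rho \colon \Fbar \to \Sigma^{2p-1}P \otimes_{A} N \to \Sigma^{2p-1}N.
\]
We first check that $\rho \circ \xi \colon \Sigma^{2p-2}k \to \Sigma^{2p-1}N$ is a unit multiple of $\Sigma^{2p-2}h$.

As in (\ref{eq:bottom_class}), we have $\tau_{\geq 1}(\Z \otimes_{\Sph} \F_{p}) \simeq \Sigma (\tau_{\geq 1}\Sph) \otimes_{\Sph} \F_{p}$. The bottom homotopy group of this spectrum lies in degree $2p-2$ and is generated by the suspension of $\alpha_{1} \in \pi_{2p-3}\Sph$, where $\alpha_{1} = \eta$ for $p = 2$. It maps isomorphically onto $\pi_{2p-2}(\F_{p} \otimes_{\Sph} \F_{p})$, which by (b) is generated by the image of $\xi$. On the other hand, the composite
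\[
S^{2p-3} \xrightarrow{\ \alpha_{1}\ } \tau_{\geq 1}\Sph \to \Tot(\tau_{\geq 1}R) \to \Tot(\Sigma^{q}\pi_{q}R)
\]
is the class detecting $\alpha_{1}$ in the $\Ebar$-based Adams--Novikov spectral sequence, which is $[t_{1}]$ up to a unit \cite[\S 4.4]{Rav04}. By naturality of (\ref{eq:bottom_class}), the image of $\xi$ in $\widetilde{B}$ is thus a unit multiple of
\[
\Sigma^{2p-2}k \xrightarrow{\ h\ } \Sigma^{2p-1}N \to \Sigma^{2p-1}P \otimes_{A} N \to \widetilde{B},
\]
in which the middle arrow, induced by $A \to P$, is a section of the truncation. Since $B$ is $p$-truncated, $[\Sigma^{2p-1}k, B] = 0$, and so this map has only one lift to the fibre of $\widetilde{B} \to B$. We deduce that $\rho \circ \xi \doteq \Sigma^{2p-2}h$.

The map $\partial$ is $F$-linear, and $F$ acts on its target through $\pi_{0}F = k$. It therefore factors as $B \to Y \xrightarrow{\partial'} \Sigma^{2p}N$. By construction, the restriction of $\partial$ to $C$ is the boundary map $C \to \Sigma \Fbar$ followed by $\Sigma \rho$. Hence the restriction of $\partial'$ to $Z$ is the composite
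\[
Z \to \Sigma \Fbar \otimes_{F} k \to \Sigma^{2p}N,
\]
where the second arrow is adjoint to $\Sigma\rho$. The first arrow comes from a map of $\F_{p}$-modules and is an isomorphism on $\pi_{2p-1}$, so we can choose $\iota \colon \Sigma^{2p-1}k \to Z$ lifting the suspension of $\xi$. By what we have just shown, $\partial' \circ \iota \doteq \Sigma^{2p-1}h$.

By the first part of Lemma \ref{lem:quotient}, there is a cofibre sequence
\[
\tau_{\geq 2p}Y \to \tau_{\geq p}Y \to \Sigma^{2p-1}k,
\]
split by $\iota$. A map from $\tau_{\geq 2p}Y$ to $\Sigma^{2p}N$ is determined by its effect on $\pi_{2p}$, so by the second part it is null. Thus the restriction of $\partial'$ to $\tau_{\geq p}Y$ factors through $\Sigma^{2p-1}k$, necessarily by way of $\partial' \circ \iota$. The restriction of $\partial$ to $\tau_{\geq p}B$ is then a unit multiple of $\Sigma^{2p-1}h \circ g$, and the third part identifies this with $\Sigma^{p}(h \cdot e^{p-1})$.
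\end{proof}

It remains to put the three propositions together.

\begin{theorem}
\label{thm:main}
Let $n \geq p$ and let $J \subseteq E(n)_{*}$ be a proper invariant ideal containing $I_{p}$. There is no spectrum $X$ such that $E(n)_{*}X \simeq E(n)_{*}/J$ as $E(n)_{*}E(n)$-comodules.
\end{theorem}

\begin{proof}
If $X$ existed, $\partial$ would be null by Proposition \ref{prop:obstruction}. Then $\theta = 0$ by Proposition \ref{prop:obstruction_is_theta}, which contradicts Proposition \ref{prop:theta_nonzero}.
\end{proof}

For the maximal ideal, no assumption on the coaction is needed.

\begin{cor}
\label{cor:residue_field}
Let $n \geq p$. There is no spectrum $X$ with $E(n)_{*}X \simeq K(n)_{*}$ as $E(n)_{*}$-modules, and no $K(n)$-local spectrum $X$ with $\pi_{*}L_{K(n)}(E \wedge X) \simeq E_{*}/\mfrak$ as $E_{*}$-modules.
\end{cor}

\begin{proof}
A coaction on $K(n)_{*}$ is given by a grouplike element $\gamma \in S(n)$. If $\gamma$ has filtration exactly $f$ in the sense of Theorem \ref{thm:ravenel}, then its coproduct $\gamma \otimes \gamma$ has filtration exactly $2f$. So $f = 0$ and $\gamma = 1$. The coaction is thus the standard one, and the first claim is the case $J = I_{n}$ of Theorem \ref{thm:main}.

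In the second case, the Morava module of $X$ is finite in each degree, so $X$ is a retract of the localization of a finite spectrum of type $n$ \cite[8.5]{HS99}. Hence $E \wedge X$ is already $K(n)$-local, and
\[
E_{*} \otimes_{E(n)_{*}} E(n)_{*}X \simeq E_{*}X \simeq E_{*}/\mfrak.
\]
The graded ring $E_{*}$ is faithfully flat over $E(n)_{*}$, and $\mfrak = I_{n}E_{*}$. It follows that $E(n)_{*}X$ is annihilated by $I_{n}$ and has dimension one over $K(n)_{*}$. A suspension of $X$ then contradicts the first claim.
\end{proof}

\begin{rem}
At $p = 2$, we have $e = h$, so that $\theta = h^{2}$ is the image of $\eta^{2}$. This is the familiar obstruction $\eta^{2} \in \langle 2, \eta, 2 \rangle$ to the existence of $V(1)$, and the case $n = p = 2$ of Corollary \ref{cor:residue_field} is presumably known to experts.

Since $V(0)$ exists at every prime and $V(1)$ at every odd prime, the corollary shows that for $p \leq 3$ a local Smith--Toda complex of height $n$ exists exactly when $n < p$. At $p = 5$, the existence of $V(2)$ leaves only the height $n = 4$ undecided by these results. Our argument says nothing when $n < p$, because the maximal ideal then has fewer than $p$ generators and the $p$-th exterior power which carries the obstruction is zero.
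\end{rem}

\end{document}
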